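\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\CC}{\mathbb C}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gon}{gon}

\begin{document}

\title[Mercat's conjecture in large genus]{Mercat's conjecture and a higher rank Brill--Noether theorem for general curves of large genus}
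\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mercat's conjecture in every rank $r$ for the general curve whose genus $g$ is large in terms of $r$. In particular, its rank $r$ Clifford index is $\lfloor (g-1)/2\rfloor$. We also prove a Brill--Noether non-existence theorem in arbitrary rank. For fixed $k>r$ and large $g$, a semistable bundle of rank $r$ with $k$ sections on a general curve has Brill--Noether number at least $1-\gcd(r,k)^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge4$. For a vector bundle $E$ of rank $r$, degree $d$ and slope $\mu(E)=d/r$, put
\[
\gamma(E)=\mu(E)-\frac{2h^0(E)}{r}+2 .
\]
Lange and Newstead \cite{LN1} defined $\Cliff_r(C)$, which they denote by $\gamma_r'$, as the minimum of $\gamma(E)$ over semistable bundles of rank $r$ with $\mu(E)\le g-1$ and $h^0(E)\ge 2r$. Their second index $\gamma_r(C)$ is defined in the same way with $h^0(E)\ge r+1$. Direct sums of line bundles show that $\Cliff_r(C)\le\Cliff_1(C)$.

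Mercat \cite{Me} conjectured the following bounds for semistable $E$, where $\gamma_1=\Cliff_1(C)$ (see \cite[Conjecture 3.1]{LN1}):
\begin{itemize}
\item[(M1)] if $\gamma_1+2\le\mu(E)\le 2g-4-\gamma_1$, then $h^0(E)\le r+(d-\gamma_1r)/2$;
\item[(M2)] if $1\le\mu(E)\le\gamma_1+2$, then $h^0(E)\le r+(d-r)/(\gamma_1+1)$.
\end{itemize}
They imply $\Cliff_r(C)=\Cliff_1(C)$, and this equality is usually called Mercat's conjecture. It was originally proposed for general curves \cite[\S3]{Ne}.

\subsection*{Previous results}
Lange and Newstead \cite{LN2} bounded $\Cliff_3$ from below. For a general curve their bound is about $g/3$. Bakker and Farkas \cite{BF} proved the conjecture in rank two for general curves of every genus. In rank three it fails for the general curves of genus $9$ and $11$ \cite{LMN}, and for general curves on K3 surfaces in all large genera \cite{FO}.

Feyzbakhsh and Li \cite{FL} computed $\Cliff_r$ for curves generating the Picard group of a K3 surface. For a general curve of genus $g\ge r^2\geq 4$ their result gives
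\[
\Cliff_r(C)\ \ge\ \frac2r\Big(g-1-\Big\lfloor\frac gr\Big\rfloor\Big).
\]
To my knowledge this is the best previous bound. It is about $4g/9$ for $r=3$ and less than $2g/r$ in general, while the conjectured value is $\lfloor(g-1)/2\rfloor$. It is exact on those K3 sections, so specializing to them cannot give more by semicontinuity.

\subsection*{New results}

\begin{mainthm}\label{A}
For every $r\ge1$ there is $g_0(r)$ such that the following hold on a general curve $C$ of genus $g\ge g_0(r)$.
\begin{enumerate}
\item $\Cliff_r(C)=\lfloor (g-1)/2\rfloor$, and both \textup{(M1)} and \textup{(M2)} hold in rank $r$.
\item Every bundle computing $\Cliff_r(C)$ has $h^0=2r$. If $g$ is even, it is an iterated extension of line bundles of degree $g/2+1$ with two sections.
\item $\gamma_r(C)=\frac1r\big(g-\lfloor \frac{g}{r+1}\rfloor+r-2\big)$.
\end{enumerate}
\end{mainthm}

For large genus this answers Questions 3.9, 3.10 and 3.11 of Newstead's list \cite{Ne}. The method gives more. Recall the Brill--Noether number
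\[
\beta(r,d,k)=r^2(g-1)+1-k\big(k-d+r(g-1)\big).
\]

\begin{mainthm}\label{B}
For all $k>r\ge1$ there is $g_0(r,k)$ with the following property. If a general curve of genus $g\ge g_0(r,k)$ carries a semistable bundle of rank $r$ and degree $d$ with $h^0\ge k$, then
\[
\beta(r,d,k)\ \ge\ 1-\gcd(r,k)^2 .
\]
In particular, if $r$ and $k$ are coprime, there is no such bundle when $\beta(r,d,k)<0$.
\end{mainthm}

The case $r=1$ is the theorem of Griffiths and Harris \cite{GH}. The cases $k=r+1$ (see \cite[\S4]{LN1}) and $(r,k)=(2,4)$ (see \cite{BF}) were also known. The gcd term is needed: a direct sum of $r$ copies of a line bundle with Brill--Noether number zero has $\beta=1-r^2$.

The starting point is a bound that is uniform in the rank. The bound of \cite{FL} at slope $g-1$ is about $rg/4$.

\begin{mainthm}\label{C}
There is an absolute constant $c_0$ such that, on a very general curve of genus $g\ge2$, every semistable bundle $E$ with $\mu(E)\le g-1$ satisfies
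\[
h^0(E)\le c_0\,\rk(E)\,\frac{g}{\log g}.
\]
\end{mainthm}

Some lower bound on $g$ is necessary in Theorem \ref{A}, by \cite{LMN}. Our proof gives no explicit value of $g_0$, and does not decide whether $g_0(r)$ can be taken independent of $r$ in part (1).

\subsection*{Method}
Theorem \ref{C} is proved on a hyperbolic surface of large systole (\S\ref{s2}). It says that, up to $o(g)$, the cohomology of a sheaf of bounded rank is determined by its Harder--Narasimhan slopes. A map from a general curve to a Grassmannian deforms with the curve, so its normal sheaf has at least $3g-3$ sections. These two facts give Theorem \ref{B} to leading order in $g$ (\S\ref{s3}).

Two further steps remove the error term. In \S\ref{s4} we prove an exact vanishing theorem for normal sheaves. In \S\ref{s5} we show that, in the borderline case, the curves sweep out a Hermitian symmetric space. The vanishing theorem then justifies a count of parameters in that space.

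Several ideas have precedents. The proof of Theorem \ref{C} is a limit multiplicity argument in the style of DeGeorge and Wallach \cite{DW}. First-order deformations over moduli are used as in Arbarello--Cornalba \cite{AC} and Landesman--Litt \cite{LL}. The relation between positive parts of normal sheaves and swept subvarieties appears in Lehmann--Riedl--Tanimoto \cite{LRT}. Lemma \ref{strict} is the usual argument for Fontaine's weakly admissible filtered modules.

\section{Proof of Theorem \ref{C}}\label{s2}

Fix $r,d,k$. In a smooth family of curves, the fibres carrying a semistable bundle of rank $r$ and degree $d$ with $h^0\ge k$ form a closed subset of the base. This follows from boundedness, Langton's theorem \cite{La} and semicontinuity. So it suffices to find one curve of each genus satisfying the bound. By Clifford's theorem for semistable bundles \cite[Theorem 2.1]{BGN}, we may assume that $g$ is large.

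In every large genus there is a closed hyperbolic surface $C$ with systole $\ell\ge\frac1{10}\log g$ \cite{LP,KS}. By Jordan--H\"older we may assume that $E$ is stable, of rank $r$ and slope $\alpha(g-1)$ with $0\le\alpha\le1$. By the Narasimhan--Seshadri theorem \cite{NS,Do}, $E$ has a Hermitian metric whose curvature is a constant scalar times the hyperbolic area form.

Given $x\in C$, uniformize $C$ by the unit disc with $0\mapsto x$. The area form is $4(1-|z|^2)^{-2}dA$, where $dA$ is Lebesgue measure. The pulled-back metric on $E$ is $(1-|z|^2)^\alpha$ times a flat metric. So a section $s$ becomes a holomorphic function $u$ with values in $\CC^r$, and $|s|^2=(1-|z|^2)^\alpha|u|^2$.

The disc $|z|<t=\tanh(\ell/4)$ embeds in $C$. Since $|u|^2$ is subharmonic and $\alpha\le1$,
\[
\|s\|_{L^2}^2\ \ge\ |u(0)|^2\int_{|z|<t}\frac{4\,dA}{1-|z|^2}
=8\pi\log\cosh(\ell/4)\,|s(x)|^2 .
\]
Evaluation at $x$ has rank at most $r$. Hence an orthonormal basis $(s_i)$ of $H^0(E)$ satisfies $\sum_i|s_i(x)|^2\le r/(8\pi\log\cosh(\ell/4))$. Integrating over $C$, which has area $4\pi(g-1)$, gives
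\[
h^0(E)\le\frac{r(g-1)}{2\log\cosh(\ell/4)} .
\]
This proves the theorem. \qed

\medskip
Call a curve \emph{good} if it satisfies the bound of Theorem \ref{C}. If one fibre of a family over an irreducible base is good, then so are the very general fibre and the geometric generic fibre.

\section{Large families of curves}\label{s3}

\subsection{Asymptotic conventions}\label{conv}
We will prove Theorems \ref{A} and \ref{B} by contradiction, from counterexamples in an infinite set of genera. Fix a non-principal ultrafilter on that set. From now on every object depends on $g$, and an assertion \emph{holds} if it holds on a set of genera belonging to the ultrafilter. Limits, the word ``bounded'', and $o(g)$ are understood along the ultrafilter. Thus bounded integers may be regarded as constants.

A bar denotes the limit after division by $g$. For example, $\bar\mu(E)=\lim\mu(E)/g$ and $\bar\chi(T_C)=-3$.

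Let $F$ be a coherent sheaf of bounded rank on a curve of genus $g$. Its \emph{limit slopes} are the numbers $\bar\mu$ of the Harder--Narasimhan factors of $F/\text{torsion}$. We call $F$ \emph{positive} if all its limit slopes are $>1$. Torsion sheaves are positive, and so are quotients of positive sheaves. A vector bundle is \emph{pure of slope} $a\in\mathbb R$ if all its limit slopes equal $a$.

Tensor products of semistable bundles are semistable, so the limit slopes of a tensor product are the sums of those of the factors. If a bundle $G$ has limit slopes $\le a$, then every subsheaf $F$ has $\overline{\deg}\,F\le a\rk F$, with equality exactly when $F$ is pure of slope $a$. In that case the saturation $F^{\rm sat}$ is pure of slope $a$. If $G$ is itself pure of slope $a$, then so is $G/F^{\rm sat}$.

\begin{lemma}\label{RR}
Let $F$ be a coherent sheaf of bounded rank on a good curve. Let $F^+\subset F$ be the subsheaf formed by the torsion and the Harder--Narasimhan factors of slope $>g-1$. Then
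\[
h^0(F)=\chi(F^+)+o(g).
\]
In particular, $h^1(F)=o(g)$ if $F$ is positive, and $h^0(F)=o(g)$ if $F$ is locally free with limit slopes $\le1$.
\end{lemma}

\begin{proof}
Goodness gives $h^0(F/F^+)=o(g)$. With Serre duality it also gives $h^1(F^+)=o(g)$.
\end{proof}

\subsection{Families and cuts}
A \emph{large family} is a smooth projective family $\pi:\cC\to M$ of genus $g$ curves over a smooth irreducible complex variety such that
\begin{itemize}
\item some fibre is good;
\item the Kodaira--Spencer map is generically injective;
\item $\dim M=3g-o(g)$.
\end{itemize}
An \'etale chart of the moduli stack $\mathcal M_g$ is an example.

We write $C$ for the geometric generic fibre, and $U$ for the fibre of $T_M$ at the geometric generic point. Thus $U\subset H^1(T_C)$ and $\overline{\dim}\,U=3$. Finitely many sheaves, maps and points on $C$ extend over $\cC$ after $M$ is replaced by a variety \'etale over it. We make such replacements without comment. We also shrink $M$ so that the discrete invariants in use are the same on all fibres. These include ranks, degrees, Harder--Narasimhan slopes, and ranks of maps on cohomology.

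A \emph{cut} replaces $M$ by a component of a very general fibre of a dominant morphism $e:M\to M_0$ with $\dim M_0=o(g)$. The result is again a large family. A cut replaces $U$ by $U'=\ker de$, and any given subspace $D\subset U$ by $D\cap U'$. It preserves the discrete invariants, and all other constructible properties, of the objects already chosen.

Let $X$ be a smooth complex projective variety of bounded dimension, and let $f:\cC\to X$ be non-constant on $C$. On $C$ put
\[
T_f=f^*T_X,\qquad N_f=T_f/T_C .
\]
There is an exact sequence $0\to T_C\to T_{\cC}|_C\to U\otimes\cO_C\to0$. So $df$ induces a map $U\to H^0(N_f)$. It is injective, because its composite with $H^0(N_f)\to H^1(T_C)$ is the Kodaira--Spencer map.

For $D\subset U$, let $B(f,D)\subset N_f$ be the subsheaf generated by $D$, and let $\Pi(f,D)\subset T_f$ be its preimage. Equivalently, $\Pi(f,D)$ is the image under $df$ of the tangent vectors of $\cC$ lying over $D$.

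\begin{lemma}\label{cut}
\begin{enumerate}
\item Given $D\subset U$, there is a cut after which $B(f,D)$ is positive.
\item If $B(f,D)$ is positive, then $\bar\chi(\Pi(f,D))=\bar h^0(B(f,D))-3\ge\overline{\dim}\,D-3$.
\item $T_f$ has a limit slope $\ge1$.
\item Suppose that $B(f,U)$ is positive and $T_f$ has limit slopes $\le1$. Then $\Pi(f,U)$ is pure of slope $1$, and $U$ has codimension $o(g)$ in $H^0(B(f,U))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Among subspaces $D_1\subset D$ of codimension $o(g)$, choose one for which $B(f,D_1)$ has the smallest rank. Let $P$ be the saturation of $B(f,D_1)$, so that $N_f/P$ is locally free. The image of $D$ in $H^0(N_f/P)$ has dimension $m=o(g)$. Choose points $p_1,\dots,p_m\in C$ such that no non-zero section in this image vanishes at all of them.

Regard the $p_i$ as sections of $\pi$, and put $e=(f\circ p_i)_i:M\to X^m$. The sections of $N_f$ coming from $\ker de$ vanish at every $p_i$. Hence $D'=D\cap\ker de$ lies in $H^0(P)$, and $B(f,D')$ also has the smallest rank.

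Suppose that $B(f,D')$ is not positive. Then it has a non-zero locally free quotient $Q$ with limit slopes $\le1$. By Lemma \ref{RR}, the kernel of $D'\to H^0(Q)$ has codimension $o(g)$. This kernel generates a sheaf of smaller rank, a contradiction. So the cut defined by $e$ works.

(2) Use Lemma \ref{RR} and $\bar\chi(T_C)=-3$.

(3), (4) If $B(f,U)$ is positive, as we may arrange by (1), then $\bar\chi(\Pi(f,U))\ge0$. This says that $\bar\mu(\Pi(f,U))\ge1$, which gives (3). Under the hypothesis of (4), equality must hold here and in (2).
\end{proof}

\subsection{The Brill--Noether bound to leading order}

\begin{prop}\label{lead}
Let $C$ be the geometric generic fibre of a large family, and let $k>r$ be bounded. Let $E$ be a bundle of rank $r$ on $C$, and let $V\subset H^0(E)$ have dimension $k$. Then
\[
\bar\mu_{\max}(E)\ge 1-r/k .
\]
If equality holds and $V$ generates $E$, then $E$ is pure of slope $1-r/k$, and the kernel $S$ of $V\otimes\cO_C\to E$ is pure of slope $-r/k$.
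\end{prop}

\begin{proof}
We may replace $E$ by the subsheaf generated by $V$, and assume that $a=\bar\mu_{\max}(E)$ is finite. Let $S_1\subset S$ be the maximal destabilizing subbundle, and put $Q_1=(V\otimes\cO_C)/S_1$. The slopes of $S$ are $\le0$, so $\bar\mu_{\max}(Q_1)\le a$.

Since $H^0(S)=0$, the subbundle $S_1$ defines a non-constant map $f$ to a Grassmannian, with $T_f=S_1^*\otimes Q_1$. Lemma \ref{cut}(3) gives $\bar\mu(S_1)\le a-1$. Therefore
\[
0=\overline{\deg}\,S+\overline{\deg}\,E\le(k-r)(a-1)+ra=ka-(k-r).
\]
Both assertions follow.
\end{proof}

\subsection{Orders of vanishing along a swept subvariety}
Let $\mathcal X\to L$ be a smooth proper holomorphic family of curves over a connected complex manifold, and let $f:\mathcal X\to X$ be holomorphic. Put $\Pi=df(T_{\mathcal X})\subset f^*T_X$ and $W=f^*T_X/\Pi^{\rm sat}$. Assume that both are locally free.

Near a general point of $\mathcal X$, the map $f$ is a submersion onto a submanifold of $X$, and $W$ is the pull-back of its normal bundle. Call a global section of $W$ \emph{basic} if, near such a point, it is the pull-back of a section of that normal bundle.

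\begin{lemma}\label{osc}
Let $\Phi$ be a finite-dimensional vector space, and let $\Phi\to H^0(\mathcal X,W)$ be a linear map with kernel $\Phi_0$ whose image consists of basic sections. There is a filtration $\Phi\otimes\cO=F_0\supset F_1\supset\cdots$, with $F_j=\Phi_0\otimes\cO$ for large $j$, and there are exact sequences
\[
0\to F_{j+1}\to F_j\to W\otimes\Sym^j\Pi^* .
\]
At a general point, the fibre of $F_j$ consists of the elements vanishing to order at least $j$. The sequences remain exact on a general curve of the family.
\end{lemma}

\begin{proof}
For $j\ge1$, let $F_j$ be the kernel of the map from $\Phi\otimes\cO$ to the bundle of $(j-1)$-jets of $W$ on $\mathcal X$. Taking leading terms gives a map $F_j\to W\otimes\Sym^j\Omega^1_{\mathcal X}$ with kernel $F_{j+1}$.

Since $T_{\mathcal X}\to\Pi$ is surjective, $W\otimes\Sym^j\Pi^*$ is a subbundle of the target. The sections are basic, so the leading terms lie in this subbundle on a non-empty open set, and hence everywhere. The sheaves $F_j$ are saturated, so the filtration stabilizes. Its limit is $\Phi_0\otimes\cO$, because a section vanishing to infinite order at a point is zero. The last assertion follows from generic flatness.
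\end{proof}

When the data are algebraic, so is the filtration.

\section{A vanishing theorem for normal sheaves}\label{s4}

\begin{theorem}\label{van}
Let $\cC\to M$ be a large family, let $X$ be smooth and projective of bounded dimension, and let $f:\cC\to X$ be non-constant on $C$. If $T_f$ is pure of slope $1$ and $N_f$ is positive, then $H^1(C,N_f)=0$.
\end{theorem}

Lemma \ref{RR} gives only $h^1(N_f)=o(g)$, and the point is to get exact vanishing. We keep the hypotheses of the theorem throughout this section, and write $T=T_f$ and $N=N_f$. The hypotheses are preserved by cuts.

We have $\bar\chi(N)=3$. For a subsheaf $F\subset N$, Lemma \ref{RR} gives $\bar h^0(F)=3-\bar\chi(N/F^+)$. Since $N/F^+$ is positive, it follows that
\begin{equation}\label{full}
\bar h^0(F)\ge3\quad\Longrightarrow\quad N/F\text{ is torsion of length }o(g).
\end{equation}
In particular, $\Pi(f,U)$ has colength $o(g)$ in $T$.

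A quotient bundle $T\to W$ of rank $w$ determines a \emph{lift} $\tilde f:\cC\to Y$ of $f$, where $Y\to X$ is the Grassmann bundle of rank $w$ quotients of $T_X$. Let $\mathcal W$ be the tautological quotient on $Y$, so that $\tilde f^*\mathcal W=W$. Let $\vartheta:T_Y\to\mathcal W$ be the natural map. In a local frame of $\mathcal W$, it is a vector-valued $1$-form.

\begin{lemma}\label{tang}
Let $T\to W$ be a quotient bundle that is pure of slope $1$ and has rank at least $2$. Then the composite $\sigma:T_C\to W$ is non-zero, and its zero divisor $R$ has degree $o(g)$.
\end{lemma}

\begin{proof}
If $\sigma=0$, then $W$ is a quotient of the positive sheaf $N$, which is impossible.

Let $\tilde f$ be the lift given by $W$. The bundle $T_{\tilde f}$ is an extension of $T$ by $\ker(T\to W)^*\otimes W$, and the latter is pure of slope $0$. By Lemma \ref{cut}, after a cut $\tilde B=B(\tilde f,U)$ is positive and $U$ has codimension $o(g)$ in $H^0(\tilde B)$. The sheaf $\tilde\Pi=\Pi(\tilde f,U)$ surjects onto $\Pi(f,U)$. So the cokernel of $\vartheta:\tilde\Pi\to W$ is torsion, and its local lengths $c_p$ satisfy $\sum_p c_p=o(g)$.

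We show that the zeros of $\sigma$ impose linear conditions on $U$. Work on a general closed fibre, at a point $p$ of multiplicity $n$ in $R$. Choose coordinates $(z,t_1,t_2,\dots)$ on $\cC$ such that the $t_i$ come from $M$ and the relative divisor $R$ is $z^n=0$. In a local frame of $\mathcal W$, write $\vartheta(\partial_z\tilde f)=z^n\tau$, where $\tau$ is nowhere zero. For germs $\xi\in\tilde\Pi_p$ define
\[
\Lambda(\xi)=\partial_z\big(\vartheta(\xi)\big)+d\vartheta(\xi,\partial_z\tilde f).
\]
Then, for any function $u(z)$,
\[
\Lambda(\partial_{t_i}\tilde f)=\partial_{t_i}(z^n\tau)=z^n\partial_{t_i}\tau,
\qquad
\Lambda(u\,\partial_z\tilde f)=(uz^n)'\tau+uz^n\tau' .
\]
As $\rk W\ge2$, there is a surjection $q:W_p\to\cO_p$ with $q(\tau)=0$. The two formulas show that, for $1\le m\le n$, the operator $q\Lambda$ induces a $\CC$-linear map
\[
\Lambda_{p,m}:\tilde B_p/z^{2m}\tilde B_p\longrightarrow\cO_p/z^m
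\]
which kills all sections coming from $U$.

We claim that $\rk\Lambda_{p,m}\ge m-c_p$. Choose $\xi_0\in\tilde\Pi_p$ with $q\vartheta(\xi_0)=z^c$ and $c\le c_p$. Then $q\Lambda(u\xi_0)=z^cu'+au$, where $a=q\Lambda(\xi_0)$. Put $v=\min(c-1,\operatorname{ord}a)$. For $u=z^j$, the result has order exactly $j+v$ for all $j\ge0$ with at most one exception. When $c=0$ the exception is $j=0$. So at most $c$ non-negative integers fail to occur as orders, which proves the claim.

Suppose that $\overline{\deg}\,R>0$. Choose an effective divisor $R'\le R$ whose limit degree $\delta=\overline{\deg}\,R'$ is positive, and so small that $\tilde B(-2R')$ is still positive. By Lemma \ref{RR}, the map $H^0(\tilde B)\to H^0(\tilde B\otimes\cO_{2R'})$ has corank $o(g)$. So does its restriction to $U$. But the maps $\Lambda_{p,m}$, with $m$ the multiplicity of $p$ in $R'$, show that the image of $U$ has codimension at least $\deg R'-\sum c_p=\delta g-o(g)$. This is a contradiction.
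\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
Suppose that $H^1(N)\ne0$. By Serre duality there is a non-zero map $\phi:T\to K_C$ that vanishes on $T_C$. Let $D$ be the kernel of the composite $U\to H^0(N)\to H^0(K_C)$, and let $\tilde f$ be the lift given by the quotient line bundle $\phi(T)\subset K_C$.

After a cut we may assume that $B(\tilde f,D)$ is positive. Then so is its quotient $B(f,D)$. Put $b=\dim U/D$. Clearly $b\le g$. Applying \eqref{full} to the kernel of $N\to K_C$ gives
\begin{equation}\label{bpos}
\bar b>0 .
\end{equation}
We will show that $b$ is bounded.

\smallskip
\emph{Step 1: the distribution $\cD\subset T_M$ defined by $D$ is integrable.}
Let $\hat\cD\subset T_{\cC}$ be its preimage. The form $\tilde f^*\vartheta$ vanishes on $\hat\cD$. For local sections $x,y$ of $\hat\cD$, put
\[
\omega(x,y)=(\tilde f^*\vartheta)([x,y])=-d\vartheta\big(d\tilde f(x),d\tilde f(y)\big).
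\]
This pairing is $\cO$-bilinear and depends only on $d\tilde f(x)$ and $d\tilde f(y)$. It vanishes when $x$ is vertical, because then $[x,y]\in\hat\cD$. So on $C$ it defines a homomorphism $B(\tilde f,D)^{\otimes2}\to K_C$.

The source has limit slopes $>2$, and $K_C$ has limit slope $2$. Hence $\omega=0$. Applied to local lifts of two vector fields in $\cD$, this says that their bracket lies in $\cD$.

\smallskip
\emph{Step 2: all limit slopes of $\Pi=\Pi(f,D)$ are $>0$.}
Since $b\le g$, Lemma \ref{cut}(2) gives $\bar\chi(\Pi)\ge-1$. Let the Harder--Narasimhan factors of $\Pi$ have ranks $n_i$ and limit slopes $a_i$. Then
\[
a_i\le1,\qquad \sum_i n_i(1-a_i)\le1 .
\]
Suppose that some $a_i\le0$. Then the last factor $\Pi/\Pi_1$ is a line bundle of limit slope $0$, and $\Pi_1$ is pure of slope $1$, possibly zero.

The bundle $W_1=T/\Pi_1^{\rm sat}$ is pure of slope $1$. It has rank at least $2$, because $\Pi\subset\ker\phi$. The map $T_C\to W_1$ factors through the line bundle $\Pi/\Pi_1$, which has degree $o(g)$. So this map is zero or has at least $2g-o(g)$ zeros. Both possibilities contradict Lemma \ref{tang}.

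\smallskip
\emph{Step 3: $b$ is bounded.}
Put $W=T/\Pi^{\rm sat}$. By Step 1, an analytic neighbourhood of a general point of $M$ is a product $L\times\Delta$. Here $\Delta$ is a polydisc of dimension $b$, and the leaves of $\cD$ are the sets $L\times\{t\}$. Let $\mathcal X$ be the restriction of $\cC$ to $L\times\{0\}$. Then $df(T_{\mathcal X})=\Pi$.

Let $v\in\Phi=T_0\Delta$. Lift the constant vector field $v$ locally to $\cC$ and apply $df$. This gives a well-defined section $s_v\in H^0(\mathcal X,W)$. The map $v\mapsto s_v$ is injective, since $\phi$ factors through $W$ and $\phi(s_v)\ne0$ for $v\notin\cD$.

Each $s_v$ is basic. Indeed, near a general point of $\mathcal X$, the map $\cC\to X\times\Delta$ has constant rank $\rk\Pi+b$. Its local image is a smooth family of submanifolds $Z_t\subset X$, $t\in\Delta$. The section $s_v$ is the pull-back of the normal field on $Z_0$ that describes this family in the direction $v$.

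By Lemma \ref{osc}, on a general curve of $\mathcal X$ the trivial bundle of rank $b$ has a filtration whose $j$th graded piece embeds in $W\otimes\Sym^j\Pi^*$. Let $b_j$ be the rank of that piece, so that $\sum b_j=b$. By Step 2 and the purity of $T$, there are constants $c_1,c_2>0$ with $\mu_{\max}(W)\le c_1g$ and $\mu_{\min}(\Pi)\ge c_2g$. Taking degrees,
\[
0\le\sum_j b_j(c_1-jc_2).
\]
Hence the indices $j\le2c_1/c_2$ account for at least half of $\sum b_j$, and
\[
b\le2\sum_{j\le 2c_1/c_2}\rk\big(W\otimes\Sym^j\Pi^*\big).
\]
The right side is bounded. This contradicts \eqref{bpos}.
\end{proof}

\section{The borderline case}\label{s5}

Let $E$ be a bundle of rank $r$ generated by a subspace $V\subset H^0(E)$ of dimension $k>r$. For $V'\subset V$, let $E_{V'}$ be the subsheaf generated by $V'$. Call $(E,V)$ \emph{primitive} if
\[
\rk E_{V'}>\frac rk\dim V'\qquad\text{for all }0\ne V'\subsetneq V .
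\]

\begin{theorem}\label{prim}
Let $C$ be the geometric generic curve of genus $g$, and let $k>r$ be bounded. Let $(E,V)$ be a primitive pair of degree $d$ on $C$ with $\bar\mu_{\max}(E)\le1-r/k$. Then either $\beta(r,d,k)\ge0$, or $k=2r$ and $2d=r(g+3)-1$.
\end{theorem}

\subsection{Weighted bundles}
A \emph{weighted bundle} is a bundle $G$ of bounded rank with a finite increasing filtration by subbundles $G_{\le w}$, $w\in\mathbb R$, such that each $\gr_wG$ is pure of slope $w$. Duals and tensor products of weighted bundles are weighted. Subsheaves always carry the induced filtration.

\begin{lemma}\label{strict}
Let $\alpha:G\to G'$ be a filtration-preserving map of weighted bundles. Then its kernel and its image $I$ are weighted, and $\alpha(G_{\le w})=I_{\le w}$ at the generic point of $C$ for all $w$.
\end{lemma}

\begin{proof}
For a subsheaf $F$ of a weighted bundle, put $\wt F=\sum_w w\rk\gr_wF$. Then $\overline{\deg}\,F\le\wt F$, with equality exactly when $F$ is weighted. Since $\alpha(G_{\le w})\subset I_{\le w}$, we have
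\[
\wt G=\overline{\deg}\ker\alpha+\overline{\deg}\,I\le\wt\ker\alpha+\wt I\le\wt G .
\]
The last inequality is strict unless $\alpha(G_{\le w})$ and $I_{\le w}$ have the same rank for all $w$. Both inequalities must be equalities, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{prim}}
Choose a basis of $V$, so that we may treat $V$ as a fixed complex vector space. Let $X$ be the Grassmannian of its rank $r$ quotients. The pair defines a map $f:\cC\to X$, where $M$ is \'etale over $\mathcal M_g$. Let $S=\ker(V\otimes\cO_C\to E)$, so that $T=T_f=S^*\otimes E$. Since $U=H^1(T_C)$ lifts to $H^0(N_f)$,
\begin{equation}\label{zero}
H^1(T_C)\to H^1(T)\quad\text{is zero.}
\end{equation}
By Proposition \ref{lead}, $S$ and $E$ are pure of slopes $-r/k$ and $1-r/k$. So $T$ is pure of slope $1$.

Make a cut so that $B(f,U)$ is positive. Primitivity and \eqref{zero} are preserved. By Lemma \ref{cut}(4), both $\Pi=\Pi(f,U)$ and $W=T/\Pi^{\rm sat}$ are pure of slope $1$. Let $Z\subset X$ be the closure of $f(\cC)$. Let $\fh\subset\End V$ be the Lie algebra of the stabilizer of $Z$ in $GL(V)$. It consists of the elements whose vector fields on $X$ are tangent to $Z$.

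\smallskip
\emph{Step 1: the stabilizer of $Z$ has a dense orbit on $Z$.}
The filtration $S\subset V\otimes\cO_C$ makes $V\otimes\cO_C$ a weighted bundle. So $\End V\otimes\cO_C$ is weighted, with weights $-1,0,1$. Its part of weight $\le-1$ is $E^*\otimes S$. Its part of weight $\le0$ consists of the endomorphisms preserving $S$, and $\gr_1=T$. At a point of $C$, these two parts consist of the elements whose vector fields vanish at the image point in $X$ to order at least $2$ and at least $1$, respectively.

The vector fields give a map $\End V\to H^0(\cC,W)$ with basic image and kernel $\fh$. Lemma \ref{osc} gives a filtration $F_j$ of $\End V\otimes\cO_C$ and maps
\[
\alpha_j:F_j\to W\otimes\Sym^j\Pi^*,\qquad\ker\alpha_j=F_{j+1}.
\]
The target is pure of slope $1-j$, and we give it the single weight $1-j$. By the orders of vanishing just noted, $\alpha_j$ kills the part of weight $<1-j$. So $\alpha_j$ preserves filtrations. By Lemma \ref{strict}, $F_1,F_2,F_3$ are weighted, and generically
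\begin{equation}\label{sums}
F_1=F_2+(F_1)_{\le0},\qquad F_2=F_3+(F_2)_{\le-1}.
\end{equation}
The limit slopes of $F_3$ are $\ge-1$. For all $j\ge3$, the target of $\alpha_j$ has slopes at most $\mu_{\max}(W)-3\mu_{\min}(\Pi)=-2g+o(g)$. So $\alpha_j=0$ for $j\ge3$. Hence $\fh\otimes\cO_C=F_3$, and this bundle is weighted.

Let $z\in Z$ be general, and let $S_z\subset V$ be the corresponding subspace. Consider the fibres of the $F_j$ at a general point of $\cC$ above $z$. The fibre of $F_1$ maps onto $T_zZ$. By \eqref{sums}, so does $\fh$. Thus the orbit of $z$ is dense in $Z$.

We also record that
\begin{equation}\label{proj}
\fh\text{ contains a projector }h:V\to V\text{ with image }S_z .
\end{equation}
Indeed, the vector field of any projector onto $S_z$ vanishes at $z$, with scalar linear part. This linear part preserves $T_zZ$, so the projector lies in the fibre of $F_2$. By \eqref{sums}, it differs from an element $h\in\fh$ by an element of $\Hom(V/S_z,S_z)$. Then $h$ is again a projector onto $S_z$.

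\smallskip
\emph{Step 2: $\fh=\CC\oplus\fs$, where $\fs$ is simple and acts irreducibly on $V$.}
Let $A\subset\End V$ be the associative algebra generated by $\fh$. Its radical $J$ is the kernel of the trace form $\operatorname{tr}_V(xy)$ on $A$. Since $1\in\fh$, products of $k^2$ elements of $\fh$ span $A$. Apply Lemma \ref{strict} in turn to the three maps
\[
\fh^{\otimes k^2}\to\End V,\qquad A\to A^*,\qquad J\otimes V\to V,
\]
each tensored with $\cO_C$. We find that $A\otimes\cO_C$, $J\otimes\cO_C$ and $JV\otimes\cO_C$ are weighted.

Put $k'=\dim JV$ and $r'=\rk E_{JV}$. The weighted bundle $JV\otimes\cO_C$ has degree zero, so
\[
0=(1-r/k)\,r'-(r/k)(k'-r')=r'-(r/k)k' .
\]
As $J$ is nilpotent, $JV\ne V$. Primitivity now forces $JV=0$. So $V$ is a semisimple $\fh$-module.

By \eqref{proj}, a decomposition $V=V_1\oplus V_2$ of $\fh$-modules decomposes $S_z$ for general $z$. Then $\rk E_{V_1}+\rk E_{V_2}=r$, and primitivity forces one summand to vanish. Hence $V$ is irreducible, and $\fh=\CC\oplus\fs$ with $\fs$ semisimple.

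Now $V$ is a tensor product of irreducible representations of the simple factors of $\fs$. The semisimple element $h$ has only two eigenvalues, so it has a non-zero component in exactly one factor. Write $V=V_1\otimes V_2$, where $V_1$ belongs to that factor. Then $S_z$ has the form $S'\otimes V_2$, and so does every point of its orbit. For a line $l\subset V_2$, the subspace $V_1\otimes l$ therefore generates a subsheaf of rank $(r/k)\dim V_1$. Primitivity gives $\dim V_2=1$, so $\fs$ is simple.

\smallskip
\emph{Step 3: counting parameters in $Z$.}
Let $G\subset SL(V)$ be the connected group with Lie algebra $\fs$. The eigenvalues of $\operatorname{ad}h$ on $\fs$ are $-1,0,1$. The stabilizer $P$ of $S_z$ has Lie algebra $\fs_0\oplus\fs_1$, so it is a maximal parabolic subgroup. The dense orbit is therefore closed, and $Z=G/P$.

The unipotent radical of $P$ acts trivially on $T_zX=\Hom(S_z,V/S_z)$. Hence $T_Z$ is a direct summand of $T_X|_Z$. Moreover $h$ acts on $T_zX$ by a scalar, and a character of $P$ is determined by its value on the traceless part of $h$. It follows that
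\begin{equation}\label{same}
\mu(f^*T_Z)=\mu(T).
\end{equation}

The bundle $f^*T_Z=\Pi^{\rm sat}$ is pure of slope $1$. The sheaf $f^*T_Z/T_C$ contains $B(f,U)$ with torsion quotient, so it is positive. Theorem \ref{van}, with target $Z$, shows that $H^1(T_C)\to H^1(f^*T_Z)$ is surjective. This map is also zero, by \eqref{zero} and the splitting. Thus $H^1(f^*T_Z)=0$.

Next, $\fs$ injects into $H^0(C,f^*T_Z)$, even after extension of scalars to the field of $C$. It suffices to show that an endomorphism $\xi$ of $V$ preserving $S$ is scalar. Subtracting an eigenvalue, we may assume that $\ker\xi\ne0$. Since $\xi$ induces an endomorphism of $E$, we have $\rk E_{\ker\xi}+\rk E_{\operatorname{im}\xi}\le r$. This contradicts primitivity unless $\xi=0$.

So $\chi(f^*T_Z)\ge\dim G$. By \eqref{same},
\begin{equation}\label{count}
\frac{\chi(T)}{r(k-r)}\ \ge\ \frac{\dim G}{\dim Z},
\end{equation}
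where $\chi(T)=kd-r(k-r)(g-1)=\beta(r,d,k)+k^2-1$.

\smallskip
\emph{Step 4: the possible $Z$.}
The irreducible representations of simple Lie algebras in which some semisimple element has exactly two eigenvalues were classified by Satake \cite{Sa}; see also \cite[1.3.9]{De} and \cite[\S3]{Se}. Up to isomorphism of the pair $(\fs,V)$, the list is as follows.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{l|l|l|l}
\fs & V & Z & \dim G/\dim Z\\ \hline
\mathfrak{sl}_k & \text{standard} & X & (k^2-1)/(r(k-r))\\
\mathfrak{sl}_{m+1} & \bigwedge^j\CC^{m+1},\ 2\le j\le m-1 & \mathbb P^m & m+2\\
\mathfrak{so}_{2r},\ r\ge4 & \text{standard} & OG(r,2r) & 4+2/(r-1)\\
\mathfrak{so}_{n+2},\ n\ge5 & \text{spin or half-spin} & \text{quadric }Q^n & (n+1)(n+2)/(2n)\\
\mathfrak{sp}_{2r},\ r\ge2 & \text{standard} & LG(r,2r) & 4-2/(r+1)
\end{array}
\]
In the first row, \eqref{count} says exactly that $\beta\ge0$. In the second row, $\{r,k-r\}=\{\binom mj,\binom m{j-1}\}$, so
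\[
\frac{k^2}{r(k-r)}=\frac{(m+1)^2}{j(m+1-j)}\le m+1 ,
\]
and \eqref{count} gives $\beta>0$.

In the last three rows $k=2r$, so $k^2/(r(k-r))=4$, and
\begin{equation}\label{b2r}
\beta(r,d,2r)=r\big(2d-r(g+3)\big)+1 .
\end{equation}
In the third and fourth rows $\dim G/\dim Z>4$, so again $\beta>0$. In the last row, \eqref{count} gives $2d\ge r(g+3)-2r/(r+1)$, hence $2d\ge r(g+3)-1$. If this inequality is strict, then $\beta>0$ by \eqref{b2r}. This proves Theorem \ref{prim}. \qed

\section{Proofs of Theorems \ref{A} and \ref{B}}

For fixed $g$, $r$ and $k$, each assertion of the two theorems is a constructible condition on the curve. Suppose that one of them fails for the general curve in infinitely many genera. Then it fails for the geometric generic curve $C$ in those genera. So it suffices to prove the assertions for $C$, with the conventions of \S\ref{conv}.

\begin{lemma}\label{sub}
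Let $E$ be a semistable bundle of rank $r$ on $C$ with $h^0(E)\ge k>r$ and $\bar\mu(E)\le1-r/k$. Then $E$ has a subsheaf $E'$, of rank $r'\geq1$ and degree $d'$, with a space of sections of dimension $k'=r'k/r$, such that either $\beta(r',d',k')\ge0$, or $k'=2r'$ and $2d'=r'(g+3)-1$.
\end{lemma}

\begin{proof}
Choose a non-zero subspace $V'\subset H^0(E)$ of least dimension $k'$ such that $E'=E_{V'}$ has rank $r'\le(r/k)k'$. Then $k'\le k$. By Proposition \ref{lead},
\[
1-r'/k'\le\bar\mu_{\max}(E')\le\bar\mu(E)\le1-r/k .
\]
So $r'/k'=r/k$, and $(E',V')$ is primitive by the minimality of $k'$. Apply Theorem \ref{prim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $\lambda=k/r$ and $e=\gcd(r,k)$. The function $\rho(\mu)=g-1-\lambda(\lambda-\mu+g-1)$ is increasing, and $\beta(r,d,k)=r^2\rho(d/r)+1$. We must show that $\rho(\mu(E))\ge-e^2/r^2$.

We may assume that $\rho(\mu(E))<0$. Then $\bar\mu(E)\le1-r/k$. Take $E'$ as in Lemma \ref{sub}. By semistability, $\rho(\mu(E))\ge\rho(\mu(E'))$. Since $k'/r'=k/r$, we have $r'\ge r/e$.

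If $\beta(r',d',k')\ge0$, then $\rho(\mu(E'))\ge-1/r'^2\ge-e^2/r^2$. Otherwise $\lambda=2$, so $e=r$, and $\rho(\mu(E'))=-1/r'\ge-1=-e^2/r^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The curve $C$ has gonality $\gon=\lfloor(g+3)/2\rfloor$, and $\gamma_1=\gon-2$. We first prove the following claim.

\smallskip
\emph{Let $E$ be semistable of rank $r$ with $h^0(E)\ge2r$ and $\mu(E)\le\gon$. Then $h^0(E)=2r$ and $\mu(E)=\gon$. If $g$ is even, $E$ is an iterated extension of pencils of degree $\gon$.}

\smallskip
Since $\bar\mu(E)\le\frac12$, Proposition \ref{lead} with $k=2r+1$ shows that $h^0(E)=2r$. Take $E'$ as in Lemma \ref{sub} with $k=2r$. By \eqref{b2r}, both alternatives give
\[
2d'\ge r'(g+3)-1 .
\]
If $g$ is odd, parity improves this to $2d'\ge r'(g+3)$. Then $\mu(E)\ge\mu(E')\ge\gon$.

If $g$ is even, semistability gives $2d'\le r'(g+2)$. Hence $r'=1$ and $d'=\gon=\mu(E)$. So $E'$ is a line subbundle with two sections. The quotient $E/E'$ is semistable of the same slope, with at least $2(r-1)$ sections. Induction on $r$ proves the claim.

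\smallskip
Now let $E$ be semistable with $\mu(E)\le g-1$, $h^0(E)\ge2r$ and $\gamma(E)\le\gamma_1$. Since $C$ is good, $h^0(E)=o(g)$. So $\bar\mu(E)=\bar\gamma(E)\le\frac12$, and $h^0(E)=2r$ by Proposition \ref{lead}. Thus $\mu(E)=\gamma(E)+2\le\gon$, and the claim applies. This proves $\Cliff_r(C)=\gamma_1$ and part (2).

Statement (M1) says that $\gamma(E)\ge\gamma_1$ in the given range. By Serre duality we may assume $\mu(E)\le g-1$. If $h^0(E)\ge2r$, we have just proved it. If $h^0(E)<2r$, then $\gamma(E)>\mu(E)-2\ge\gamma_1$.

For (M2), put $k=h^0(E)$. The bound is trivial if $k\le r$. If $k\ge2r$, it holds with equality by the claim. If $r<k<2r$, a violation would give $\bar\mu(E)\le(k-r)/(2r)<1-r/k$, contrary to Proposition \ref{lead}. This completes part (1).

For part (3), put $d_r=g-\lfloor g/(r+1)\rfloor+r$. Every curve satisfies $\gamma_r\le(d_r-2)/r$ \cite[Lemma 2.3]{LN1}. Let $E$, of degree $d$, compute $\gamma_r(C)$. Then $\bar\mu(E)=\bar\gamma(E)\le1/(r+1)$. This is less than $2/(r+2)$, so $h^0(E)=r+1$ by Proposition \ref{lead}. Theorem \ref{B} gives
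\[
0\le\beta(r,d,r+1)=g-(r+1)(g-d+r),
\]
that is, $d\ge d_r$. Hence $\gamma_r(C)=(d-2)/r\ge(d_r-2)/r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} E. Arbarello and M. Cornalba, \emph{Su una congettura di Petri}, Comment. Math. Helv. 56 (1981).

\bibitem{BF} B. Bakker and G. Farkas, \emph{The Mercat conjecture for stable rank 2 vector bundles on generic curves}, Amer. J. Math. 140 (2018); arXiv:1511.03253.

\bibitem{BGN} L. Brambila-Paz, I. Grzegorczyk and P. E. Newstead, \emph{Geography of Brill--Noether loci for small slopes}, J. Algebraic Geom. 6 (1997).

\bibitem{DW} D. DeGeorge and N. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. 107 (1978).

\bibitem{De} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2 (1979).

\bibitem{Do} S. K. Donaldson, \emph{A new proof of a theorem of Narasimhan and Seshadri}, J. Differential Geom. 18 (1983).

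\bibitem{FO} G. Farkas and A. Ortega, \emph{Higher rank Brill--Noether theory on sections of K3 surfaces}, Internat. J. Math. 23 (2012); arXiv:1102.0276.

\bibitem{FL} S. Feyzbakhsh and C. Li, \emph{Higher rank Clifford indices of curves on a K3 surface}, Selecta Math. 27 (2021); arXiv:1810.10825.

\bibitem{GH} P. Griffiths and J. Harris, \emph{On the variety of special linear systems on a general algebraic curve}, Duke Math. J. 47 (1980).

\bibitem{KS} M. G. Katz and S. Sabourau, \emph{Logarithmic systolic growth for hyperbolic surfaces in every genus}, Proc. Amer. Math. Soc. 153 (2025); arXiv:2407.02041.

\bibitem{LL} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. 37 (2024).

\bibitem{LMN} H. Lange, V. Mercat and P. E. Newstead, \emph{On an example of Mukai}, Glasgow Math. J. 54 (2012).

\bibitem{LN1} H. Lange and P. E. Newstead, \emph{Clifford indices for vector bundles on curves}, in Affine Flag Manifolds and Principal Bundles, Birkh\"auser, 2010; arXiv:0811.4680.

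\bibitem{LN2} H. Lange and P. E. Newstead, \emph{Lower bounds for Clifford indices in rank three}, arXiv:0912.2618.

\bibitem{La} S. G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem{LRT} B. Lehmann, E. Riedl and S. Tanimoto, \emph{Non-free sections of Fano fibrations}, preprint, 2023.

\bibitem{LP} M. Liu and B. Petri, \emph{Random surfaces with large systoles}, arXiv:2312.11428.

\bibitem{Me} V. Mercat, \emph{Clifford's theorem and higher rank vector bundles}, Internat. J. Math. 13 (2002).

\bibitem{NS} M. S. Narasimhan and C. S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).

\bibitem{Ne} P. E. Newstead, \emph{Higher rank Brill--Noether theory and coherent systems: open questions}, arXiv:2108.08169.

\bibitem{Sa} I. Satake, \emph{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. 87 (1965).

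\bibitem{Se} J.-P. Serre, \emph{Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate}, Ast\'erisque 65 (1979).

\end{thebibliography}

\end{document}
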